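\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{The complexity of isomorphism between subspaces of classical Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\ca}{2^{\N}}
\newcommand{\Ts}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\EK}{E_{K_\sigma}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Isomorphism between the subspaces of $c_0$, or of $\ell_p$ for $p\neq2$, is a complete analytic equivalence relation. The same is true for Schlumprecht's space, for its dual and for the dual of Tsirelson's space. For Tsirelson's space itself the relation is Borel, and it is Borel bireducible with the complete $K_\sigma$ equivalence relation.
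\end{abstract}

\section{Introduction.}

How hard is it to classify the subspaces of a given separable Banach space up to isomorphism? By the theorem of Gowers \cite{g} and Komorowski and Tomczak-Jaegermann \cite{kt}, the problem is trivial only for $\ell_2$. At the other extreme, Ferenczi, Louveau and Rosendal \cite{flr} showed that every analytic equivalence relation is Borel reducible to isomorphism between the subspaces of a universal space. A space with this property is called \emph{analytic complete}. Our main result is that this maximal complexity is already reached inside the classical minimal spaces other than $\ell_2$.

\begin{thm}\label{main}
The following spaces are analytic complete: $c_0$, the spaces $\ell_p$ with $1\leq p<\infty$ and $p\neq2$, Schlumprecht's space $\Sc$, its dual $\Sc^*$, and the dual $\Ts^*$ of Tsirelson's space.
\end{thm}

The study of the complexity of individual spaces goes back to a question of Godefroy and to the papers of Rosendal \cite{r1} and of Ferenczi and Rosendal \cite{fr}; see \cite{fr2} for a survey and \cite{rk} for recent work. These papers look for lower bounds, above all for a reduction of the relation $E_0$ of eventual agreement of binary sequences. Ferenczi and Galego \cite{fg} reduced the complete $K_\sigma$ equivalence relation $\EK$ to isomorphism between the subspaces of $c_0$ and of $\ell_p$, $p<2$. Cuellar Carrera \cite{cu} reduced $E_0$ in every space that is not near Hilbert, and so in $\ell_p$ for $p>2$. As far as we know, these were the best bounds for $c_0$ and $\ell_p$, and they left open even whether the relation is Borel.

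In view of Theorem \ref{main} one could expect every non Hilbertian space to be analytic complete. Our second result shows that this is false.

\begin{thm}\label{tsirelson}
Two subspaces of Tsirelson's space $\Ts$ are isomorphic if and only if they have isomorphic ultrapowers. Isomorphism between the subspaces of $\Ts$ is Borel bireducible with $\EK$. In particular, it is Borel.
\end{thm}

Rosendal had shown that the subspaces of $\Ts$ cannot be classified by real numbers \cite{r1}, and also that the relation $E_1$ is a lower bound (see \cite{fg}). We know of no earlier example of a Banach space whose complexity is neither trivial nor maximal. For operator spaces under complete isomorphism, examples of complexity $\EK$ were constructed by Oikhberg and Rosendal \cite{or}.

We review some terminology before stating the precise form of Theorem \ref{main}.

\subsection{Descriptive set theory.}

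We use the standard results of \cite{ke}, among them the universal measurability and the Baire property of analytic sets and the Kuratowski--Ulam theorem. We put $\N=\{0,1,\ldots\}$ and $k=\{0,\ldots,k-1\}$.

Banach spaces are real and operators are bounded. Unless their dimension is said to be finite, subspaces are closed and infinite dimensional. The subspaces of a separable space $X$ form a standard Borel space $\mathfrak B(X)$, whose $\sigma$-algebra is generated by the sets $\{Y: Y\cap O\neq\emptyset\}$ with $O\subset X$ open. Isomorphism, written $\cong$, is an analytic relation on $\mathfrak B(X)$.

A binary relation $\sim$ is \emph{Borel reducible} to another one $\sim'$ if there is a Borel map $\varphi$ such that $x\sim y\Leftrightarrow\varphi(x)\sim'\varphi(y)$. A relation is \emph{complete} in a class if it belongs to the class and all members of the class reduce to it. Complete analytic equivalence relations and quasi-orders were studied in \cite{lr}. Rosendal \cite{r2} proved that the relation
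$$
\alpha\,\EK\,\alpha'\iff\sup_n|\alpha(n)-\alpha'(n)|<\infty
$$
on $\prod_n\{0,\ldots,n\}$ is complete among $K_\sigma$ equivalence relations on Polish spaces.

\subsection{Bases and sums.}

An unconditional basis is \emph{subsymmetric} if it is equivalent to all its subsequences. After renorming, it is normalised, $1$-unconditional and $1$-equivalent to all its subsequences. If $E$ has a $1$-unconditional basis $(e_n)$, then $(\sum G_n)_E$ denotes the sum of the spaces $G_n$ with the norm $\big\|\sum\|g_n\|e_n\big\|_E$.

\begin{thm}\label{general}
Let $X$ be either $\Ts^*$ or $(\sum_{n\geq1}\ell_q^n)_E$, where $E$ has a subsymmetric basis, $1\leq q\leq\infty$ and $q\neq2$. For every analytic quasi-order $\preceq$ on $\ca$ there is a Borel map $x\mapsto X_x$ from $\ca$ to $\mathfrak B(X)$ such that
\begin{itemize}
\item[(a)] $X_x$ is isomorphic to a complemented subspace of $X_y$ if and only if $x\preceq y$;
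\item[(b)] $X_x\cong X_y$ if and only if $x\preceq y$ and $y\preceq x$.
\end{itemize}
\end{thm}

This contains Theorem \ref{main}. For $c_0$ and $\ell_p$ that is clear. Kutzarova and Lin \cite{kl} proved that $\Sc\cong(\sum\ell_\infty^n)_{\Sc}$, and by duality $\Sc^*\cong(\sum\ell_1^n)_{\Sc^*}$.

Here is the plan of the proof. We build a space $W$ with a conditional Schauder decomposition $(W_n)$, and an unconditional sum $R$ of copies of the finite sums of the $W_n$. Each $x\in\ca$ determines a set $A_x\subset\N$, and $X_x=[W_n]_{n\in A_x}\oplus R$. A witness to $x\preceq y$ gives an unconditional blocking of $(W_n)_{n\in A_x\setminus A_y}$, which lets $R$ absorb this part of $X_x$. Section 2 finds Hilbertian seminorms that permit all these blockings and obstruct them when $x\not\preceq y$. Section 3 provides the spaces $W_n$. They carry traces, which allow us to apply the obstruction to arbitrary operators.

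The traces come from the counterexamples to the approximation problem of Enflo \cite{en} and Szankowski \cite{sz}, and we use a separability argument of Johnson and Szankowski \cite{js}. Both were applied to reductions of $E_0$ in \cite{cu}. The idea of letting an infinite member of a compact family of sets produce a good blocking is taken from Kurka \cite{ku}.

Finally, we need the following facts about $\Ts$, for which we refer to \cite{cjt} and \cite{cs}. Here $C\geq 1$ is an absolute constant.
\begin{itemize}
\item[(T1)] $\Ts$ is reflexive and contains no $\ell_p$. Its basis $(t_i)_{i\geq1}$ is normalised and $1$-unconditional, and $(t_i)_{m<i\leq2m}$ is $2$-equivalent to the basis of $\ell_1^m$.
\item[(T2)] If $I_0<I_1<\ldots$ are finite intervals, $i_l\in I_l$ and $v_l$ is a unit vector supported in $I_l$, then $(v_l)$ is $C$-equivalent to $(t_{i_l})$. By duality, the same holds in $\Ts^*$.
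\item[(T3)] For every $d$ there is an $m$ such that all subspaces of $[t_i]_{i\geq m}$ of dimension at most $d$ embed into $\ell_1$ with distortion at most $C$.
\end{itemize}
If $m_{l+1}\geq m_l+2$ for all $l$, then (T2) shows that both $(t_{m_l})$ and $(t_{m_{l+1}})$ are equivalent to $(t_{m_l+1})$. So $(t_{m_l})$ is equivalent to its shift, and so is $(t^*_{m_l})$.

\section{Quasi-orders and Hilbertian seminorms.}

Fix an analytic quasi-order $\preceq$ on $\ca$. It is the image of the space of infinite subsets of $\N$ under a continuous map $M\mapsto(a_M,b_M)$. Let $\mathcal K$ be the closure of the set of triples $(a_M,b_M,M)$ in the compact space $\ca\times\ca\times\mathcal P(\N)$. By continuity,
\begin{equation}\label{witness}
a\preceq b\iff (a,b,M)\in\mathcal K\text{ for some infinite }M.
\end{equation}
List the clopen subsets of $\ca$ as $(U_n)_{n\in\N}$, each of them infinitely often, and put
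$$
A_x=\{n: x\in U_n\}.
$$

Let $\Pi$ be the disjoint union of $\mathcal K$ and the one point compactification $\N\cup\{\infty\}$. Each $\pi\in\Pi$ determines a partition of $\N$, whose members we call the \emph{pieces} of $\pi$. Empty pieces are ignored.
\begin{itemize}
\item The pieces of $(a,b,M)\in\mathcal K$ are $\N\setminus A_a$, $A_a\cap A_b$ and the sets $(A_a\setminus A_b)\cap I$, where $I$ runs over the level sets of the function $n\mapsto|M\cap[0,n]|$.
\item The pieces of $m\in\N\cup\{\infty\}$ are $[0,m)$ and $[m,\infty)$.
\end{itemize}
Since $a\preceq a$, every set $A_a$ is a piece of some $\pi$. We say that $\pi$ \emph{splits} a set $N\subset\N$ if $N$ meets at least two pieces of $\pi$. For finite $N$ this is a clopen condition on $\pi$.

\begin{defi}
A seminorm $h$ on $c_{00}$ is \emph{admissible} if $h^2$ is a quadratic form with rational coefficients in finitely many coordinates, and
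$$
h(\eps\xi)\leq17\,h(\xi)\qquad(\xi\in c_{00})
$$
whenever $\pi\in\Pi$ and $\eps\colon\N\to\{-1,1\}$ is constant on each piece of $\pi$.
\end{defi}

There are countably many admissible seminorms. They include $0$ and the seminorms $h^{(n)}(\xi)=|\xi_n|$. Averaging over the signs shows that, for admissible $h$ and $\pi\in\Pi$,
\begin{equation}\label{square}
\tfrac1{17}\,h(\xi)\leq\Big(\sum_{B\text{ piece of }\pi}h(1_B\xi)^2\Big)^{1/2}\leq17\,h(\xi).
\end{equation}

When $x\preceq y$, the set $A_x\setminus A_y$ is a union of finite pieces on which signs can be changed freely. The next result shows that nothing of the kind happens when $x\not\preceq y$.

\begin{prop}\label{key}
Suppose that $x\not\preceq y$ and let $A=A_x\setminus A_y$. Let $f\colon A\to\R$ and $L<\infty$ satisfy $h(f\xi)\leq L\,h(\xi)$ for all admissible $h$ and all $\xi\in c_{00}(A)$. Then there are $m\in\N$ and a clopen set $U$, with $x\in U$ and $y\notin U$, such that
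$$
|f(n)-f(n')|\leq\tfrac12\quad\text{whenever }n,n'\geq m\text{ and }U_n=U_{n'}=U.
$$
\end{prop}

\begin{proof}
Assume that the conclusion fails. The set $Z=\{z: x\preceq z\}$ is analytic and upwards closed, and it contains $x$ but not $y$. Let $\mathcal F$ be the family of all sets
$$
N(C_0,C_1,m)=\{n\geq m: C_0\subset U_n\text{ and }C_1\cap U_n=\emptyset\},
$$
where $m\in\N$ and $C_0,C_1$ are compact sets with $x\in C_0\subset Z$ and $y\in C_1\subset\ca\setminus Z$. These are subsets of $A$, and $\mathcal F$ is closed under finite intersections. As $C_0$ and $C_1$ are separated by a clopen set, our assumption gives:
\begin{equation}\label{osc}
\text{every }N\in\mathcal F\text{ contains }n,n'\text{ with }|f(n)-f(n')|>\tfrac12.
\end{equation}

\medskip\noindent\emph{Step 1. For every Borel probability measure $\nu$ on $\Pi$ there is an $N\in\mathcal F$ such that $\nu\{\pi:\pi\text{ splits }N\}<\frac12$.}

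Since $Z$ is universally measurable, we can choose $C_0,C_1$ as above so that the set of $(a,b,M)\in\mathcal K$ with $\{a,b\}\not\subset C_0\cup C_1$ has measure less than $\frac14$. The sets
$$
\{(a,b,M)\in\mathcal K: M\text{ is finite and }M\not\subset[0,m)\}\ \cup\ \{m'\in\N:m'\geq m\}
$$
decrease to $\emptyset$, so for some $m$ this set too has measure less than $\frac14$. We claim that no $\pi$ outside these two sets splits $N=N(C_0,C_1,m)$.

This is clear for $\pi\in\N\cup\{\infty\}$. If $\pi=(a,b,M)$, then for all $n\in N$ we have $n\in A_a\Leftrightarrow a\in Z$ and $n\in A_b\Leftrightarrow b\in Z$. Thus $N$ lies in $\N\setminus A_a$ or in $A_a\cap A_b$, unless $a\in Z$ and $b\notin Z$. In that case $a\not\preceq b$, so $M$ is finite by (\ref{witness}). Hence $M\subset[0,m)$, and $N$ again lies in one piece.

\medskip
A \emph{tower of height $d$ in $N$} consists of a finite probability space $(\Omega,P)$ with positive rational masses, a map $\lambda\colon\Omega\to N$, and partitions $\mathcal D_1=\{\Omega\},\mathcal D_2,\ldots,\mathcal D_d$ of $\Omega$, each refining the previous one, with the following two properties. We say here that $\pi$ splits $I\subset\Omega$ if it splits $\lambda(I)$.
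\begin{itemize}
\item[(i)] Each member of $\mathcal D_d$ consists of two points $\omega,\omega'$ of equal mass, and $|f(\lambda(\omega))-f(\lambda(\omega'))|>\frac12$.
\item[(ii)] If $\pi\in\Pi$, $l<d$ and $I\in\mathcal D_l$, then the members of $\mathcal D_{l+1}$ that lie in $I$ and are split by $\pi$ have total mass at most $\frac12P(I)$.
\end{itemize}

\noindent\emph{Step 2. There are towers of every height in every $N\in\mathcal F$.}

For $d=1$ this is (\ref{osc}). Suppose it holds for $d$ and fix $N\in\mathcal F$. To each tower of height $d$ in $N$ associate the indicator function $\chi\in C(\Pi)$ of the set of those $\pi$ that split $\Omega$. Given a probability measure $\nu$ on $\Pi$, take $N'$ from Step 1 and a tower in $N\cap N'$. Its function satisfies $\int\chi\,d\nu<\frac12$.

It follows that the convex hull of the functions $\chi$ meets the open convex set $\{g\in C(\Pi):\max g<\frac12\}$. Indeed, a functional separating the two would be positive, and after normalisation it would be a probability measure with $\int\chi\,d\nu\geq\frac12$ for all $\chi$. So there is a finite convex combination $\sum c_i\chi_i<\frac12$, and we may take the $c_i$ positive and rational. Form the disjoint union of the corresponding towers, multiply the masses in the $i$th one by $c_i$, and add the trivial partition as a new first level. This is a tower of height $d+1$ in $N$.

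\medskip\noindent\emph{Step 3. Each tower gives an admissible seminorm.}

Take a tower of height $d$. Let $\Ex_l$ be the conditional expectation on $L_2(\Omega)$ with respect to $\mathcal D_l$, and set
$$
Q=\sum_{l=1}^d(\Id-\Ex_l),\qquad h(\xi)=\big(\|\xi\circ\lambda\|_2^2+\|Q(\xi\circ\lambda)\|_2^2\big)^{1/2}.
$$
Fix $\pi\in\Pi$ and let $\Sigma$ be the set of pairs $(l,I)$ such that $I\in\mathcal D_l$ is split by $\pi$. Writing $\phi_I$ for the mean of $\phi$ on $I$, put $Q_\pi\phi=\sum_{(l,I)\in\Sigma}\phi_I1_I$. We estimate this positive semidefinite operator as in the usual proof of the Carleson embedding theorem for sparse families.

For $(l,I)\in\Sigma$, let $I_l^*$ be the set $I$ with all split members of $\mathcal D_{l+1}$ removed, and $I_d^*=I$. By (ii), $P(I)\leq2P(I_l^*)$. The sets $I_l^*$ are pairwise disjoint, because every superset of a split set is split. Doob's maximal inequality now gives
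$$
\langle Q_\pi\phi,\phi\rangle=\sum_{(l,I)\in\Sigma}P(I)\phi_I^2\leq2\int\max_l|\Ex_l\phi|^2\,dP\leq8\|\phi\|_2^2.
$$
So $\|Q_\pi\|\leq8$. Let $\eps$ be a choice of signs constant on the pieces of $\pi$. Then $\eps\circ\lambda$ is constant on every unsplit $I$, so multiplication by $\eps\circ\lambda$ commutes with $Q+Q_\pi$. Its commutator with $Q$ therefore has norm at most $16$, whence $h(\eps\xi)\leq17h(\xi)$. Thus $h$ is admissible.

\medskip
To finish, let $\xi=1_{\lambda(\Omega)}$ and $\phi=f\circ\lambda$. Since $Q$ vanishes on constants, $h(\xi)=1$. Since $(\Id-\Ex_d)Q=d(\Id-\Ex_d)$, property (i) gives
$$
h(f\xi)\geq\|Q\phi\|_2\geq d\,\|\phi-\Ex_d\phi\|_2\geq d/4.
$$
For $d>4L$ this is a contradiction.
\end{proof}

\section{Traces.}

We now give a version of Szankowski's construction \cite{sz} that leaves room for extra terms in the norm. Fix $1\leq q\leq\infty$ with $q\neq2$, and put
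$$
r_0=\min(q,2),\qquad r_1=\max(q,2),\qquad\delta=1/r_0-1/r_1>0.
$$
Write $2^k$ for the set of binary sequences of length $k$; as a numerical factor the symbol has its usual meaning. For $D\subset k$, identify $2^k$ with the set of pairs $(t,t')\in2^D\times2^{k\setminus D}$. For $\phi\colon2^k\to\R$, set
$$
\|\phi\|_D=\begin{cases}
\big\|\big(\|\phi(t,\cdot)\|_{\ell_2}\big)_{t}\big\|_{\ell_q}&\text{if }q<2,\\[3pt]
\big\|\big(\|\phi(\cdot,t')\|_{\ell_2}\big)_{t'}\big\|_{\ell_q}&\text{if }q>2.
\end{cases}
$$
A \emph{$D$-face} is a subset of $2^k$ obtained by fixing all the coordinates outside $D$. The following two facts are immediate.
\begin{itemize}
\item[(F1)] If $F$ is a $D$-face, then $\|1_F\phi\|_{\ell_{r_0}}=\|1_F\phi\|_D\leq\|\phi\|_D$.
\item[(F2)] If the coordinates in $D$ are constant on the support of $\phi$, then $\|\phi\|_D=\|\phi\|_{\ell_{r_1}}$.
\end{itemize}

Let $V=c_{00}(2^{<\N})$, with unit vectors $z_s$ and coordinate functionals $z_s^*$. We write $sj$ for the sequence $s$ followed by $j$. For $k\in\N$, $0\leq i\leq4$ and $s\in2^k$, put
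$$
D(k,i)=\{j\in\N: j\leq k-2,\ j\equiv5k+i \bmod 15\},
$$
$$
g^{k,i}_s=\begin{cases}z_s^*-z_{si}^*&\text{if }i=0,1,\\ z_s^*&\text{if }i=2,3,4,\end{cases}
\qquad
\sigma_{k,i}(v)=\big\|\big(g_s^{k,i}(v)\big)_{s\in2^k}\big\|_{D(k,i)}.
$$
Note that $|D(k,i)|\geq k/15-2$. Set
$$
\eta_k=15(k+2)\,2^{-\delta(k/15-2)},\qquad\theta_k=3\sum_{l\geq k}\eta_l,
$$
so that $\theta_k$ decreases to $0$.

\begin{lemma}\label{test}
Let $l\in\{k,k+1\}$, $i\leq4$ and $j\in\{0,1\}$, and let $F$ be a $D(l,i)$-face of $2^k$. Let $(y_s)_{s\in2^k}$ be one of the families $(z_s)$, $(z_{sj})$, $(z_s+z_{sj})$, and let $v=\sum_{s\in F}\eps_sy_s$ with $\eps_s=\pm1$. Then
$$
\sum_{(k',i')\neq(l,i)}(k'+1)\,\sigma_{k',i'}(v)\leq\eta_k|F|^{1/r_0}.
$$
\end{lemma}

\begin{proof}
Only the pairs $(k',i')$ with $|k'-k|\leq1$ can contribute. There are at most fifteen of these, and the corresponding sets $D(k',i')$ are pairwise disjoint subsets of $k$. For such a pair, the function $t\mapsto g_t^{k',i'}(v)$ takes values in $\{-1,0,1\}$. Its support lies in $\{s|_{k-1}:s\in F\}$, in $F$, or in $\{sj:s\in F\}$, according as $k'$ is $k-1$, $k$ or $k+1$. If $(k',i')\neq(l,i)$, the coordinates in $D(k',i')$ are constant on this support. So (F2) gives $\sigma_{k',i'}(v)\leq|F|^{1/r_1}=|F|^{-\delta}|F|^{1/r_0}$. Finally, $|F|\geq2^{k/15-2}$.
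\end{proof}

For $\gamma\subset\N$, let $\Lambda_\gamma=(\N\times\{0,1,2\})\cup(\gamma\times\{3\})$. A \emph{$\gamma$-space} is the completion of $V$ under a norm satisfying
\begin{equation}\label{gammanorm}
\sup_{(k,i)\in\Lambda_\gamma}\sigma_{k,i}(v)\leq\|v\|\leq\sum_{(k,i)\in\Lambda_\gamma}\sigma_{k,i}(v)+\sum_k(k+1)\,\sigma_{k,4}(v).
\end{equation}
In such a space $\|z_s^*\|\leq1$. For an operator $T$ between two of these spaces, put
$$
\beta_k(T)=2^{-k}\sum_{s\in2^k}z_s^*(Tz_s).
$$

\begin{lemma}\label{trace}
Let $T$ be an operator from a $\gamma'$-space $Y'$ to a $\gamma$-space $Y$. Then the limit $\beta(T)=\lim_k\beta_k(T)$ exists, and $|\beta(T)-\beta_k(T)|\leq\theta_k\|T\|$ for all $k$. If $k\in\gamma\setminus\gamma'$, then $|\beta(T)|\leq2\theta_k\|T\|$.
\end{lemma}

\begin{proof}
Fix $k$ and $j\in\{0,1\}$. Consider the following choices of $(l,i)$, $y_s^*$ and $y_s$, the last of them only when $k\in\gamma\setminus\gamma'$:
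$$
\begin{array}{c|c|c}
(l,i)&y_s^*&y_s\\ \hline
(k,j)&z_s^*-z_{sj}^*&z_s+z_{sj}\\
(k,2)&z_s^*&z_{sj}\\
(k+1,2)&z_{sj}^*&z_s\\
(k,3)&z_s^*&z_s
\end{array}
$$
Let $F$ be a $D(l,i)$-face of $2^k$, and put $v=\sum_{s\in F}\eps_sy_s\in Y'$ and $v^*=\sum_{s\in F}\eps_sy_s^*\in Y^*$. The functionals $y_s^*$, $s\in F$, are the $g_t^{l,i}$ with $t$ in a $D(l,i)$-face of $2^l$. So (F1), H\"older's inequality and (\ref{gammanorm}) give $\|v^*\|\leq|F|^{1-1/r_0}$.

In the first three rows $\sigma_{l,i}(v)=0$. In the last, $\sigma_{l,i}$ does not occur in the upper bound (\ref{gammanorm}) for $Y'$. Hence $\|v\|\leq\eta_k|F|^{1/r_0}$ by Lemma \ref{test}, and $|v^*(Tv)|\leq\eta_k|F|\,\|T\|$. Averaging over the signs and summing over the faces, we obtain
\begin{equation}\label{small}
\Big|2^{-k}\sum_{s\in2^k}y_s^*(Ty_s)\Big|\leq\eta_k\|T\|.
\end{equation}
Now
$$
z_s^*(Tz_s)-z_{sj}^*(Tz_{sj})=(z_s^*-z_{sj}^*)\big(T(z_s+z_{sj})\big)-z_s^*(Tz_{sj})+z_{sj}^*(Tz_s).
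$$
Average this over $s$ and $j$ and apply (\ref{small}) to the first three rows. The result is $|\beta_k(T)-\beta_{k+1}(T)|\leq3\eta_k\|T\|$, which proves the first assertion. The last row gives $|\beta_k(T)|\leq\eta_k\|T\|$ for $k\in\gamma\setminus\gamma'$, which proves the second.
\end{proof}

Thus $\beta$ is linear and $\beta(\Id)=1$. Moreover, if $T_j\to T$ pointwise, then $\beta(T_j)\to\beta(T)$, since each $\beta_k$ has this property and $\beta_k\to\beta$ uniformly on bounded sets of operators.

The next lemma is the argument of Johnson and Szankowski \cite{js}, see also \cite{cu}, applied to traces instead of projections.

\begin{lemma}\label{countable}
Let $Z$ be a separable Banach space, and for each $\gamma\subset\N$ let $Y_\gamma$ be a $\gamma$-space. Then for all but countably many $\gamma$ we have $\beta(ST)=0$ for all operators $T\colon Y_\gamma\to Z$ and $S\colon Z\to Y_\gamma$.
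\end{lemma}

\begin{proof}
Otherwise there are a constant $L$ and, for uncountably many $\gamma$, operators $S_\gamma,T_\gamma$ of norm at most $L$ with $\beta(S_\gamma T_\gamma)=1$. Choose $k$ with $4\theta_kL^2<\frac12$. As $Z$ is separable, we can find two of these sets, $\gamma\neq\gamma'$, such that $\gamma\cap k=\gamma'\cap k$ and $\|T_\gamma z_s-T_{\gamma'}z_s\|\leq1/(2L)$ for all $s\in2^k$. Then
$$
|\beta(S_\gamma T_\gamma)-\beta(S_\gamma T_{\gamma'})|\leq\tfrac12+2\theta_kL^2.
$$
By symmetry we may assume that $\gamma\setminus\gamma'\neq\emptyset$. Its elements are at least $k$, so $|\beta(S_\gamma T_{\gamma'})|\leq2\theta_kL^2$. Together these give $1\leq\frac12+4\theta_kL^2$, a contradiction.
\end{proof}

\section{Analytic complete spaces.}

We treat the two cases of Theorem \ref{general} together. In the \emph{subsymmetric case}, $(e_\tau)_{\tau\in\N}$ is the basis of $E$. In the \emph{Tsirelson case}, we take $q=\infty$, $e_\tau=t^*_{m_\tau}$ and $E=[e_\tau]$, where $m_{\tau+1}>2m_\tau$. A further growth condition on $(m_\tau)$ will be imposed in Lemma \ref{embed}. In both cases $(e_\tau)$ is normalised, $1$-unconditional and equivalent to $(e_{\tau+1})$.

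Call a seminorm a \emph{$q$-seminorm} if the associated normed space has finite dimension, the \emph{rank} of the seminorm, and embeds isometrically into $L_q$. Hilbertian seminorms of finite rank are $q$-seminorms, and so are finite $\ell_q$-sums of $q$-seminorms. Every seminorm of finite rank is an $\infty$-seminorm.

\subsection{The space $W$.}

We regard the elements of $c_{00}\otimes V$ as finitely supported functions $w\colon2^{<\N}\to c_{00}$, so that $g_s^{k,i}(w)\in c_{00}$. For admissible $h$, the formula
$$
[h,k,i](w)=\big\|\big(h(g_s^{k,i}(w))\big)_{s\in2^k}\big\|_{D(k,i)}
$$
defines a $q$-seminorm, and $[h,k,i](\xi\otimes v)=h(\xi)\sigma_{k,i}(v)$.

List the admissible seminorms as $(h_k)_{k\in\N}$, each of them infinitely often. By inserting zeros we arrange that $h_k(\xi)\leq(k+1)\|\xi\|_{\ell_1}$. Next consider the triples
$$
(h^{(n)},k,i)\quad(n,k\in\N,\ i\leq3)\qquad\text{and}\qquad(h_k,k,4)\quad(k\in\N).
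$$
Assign to them, once and for all, distinct positions $\tau\in\N$ in such a way that the seminorm in the triple at position $\tau$ depends only on the coordinates in $[0,\tau]$.

Let $(\gamma_n)$ be a sequence of subsets of $\N$. If the triple $(h,k,i)$ has position $\tau$, put $\rho_\tau=[h,k,i]$, except that $\rho_\tau=0$ for the triples $(h^{(n)},k,3)$ with $k\notin\gamma_n$. At unused positions put $\rho_\tau=0$. Let $W$ be the completion of $c_{00}\otimes V$ under the norm
$$
\|w\|=\Big\|\sum_\tau\rho_\tau(w)e_\tau\Big\|_E.
$$
The sum is finite, and $\sup_\tau\rho_\tau(w)\leq\|w\|\leq\sum_\tau\rho_\tau(w)$.

For $A\subset\N$, let $W_A$ be the closure of $c_{00}(A)\otimes V$, and write $W_n=W_{\{n\}}$. By (\ref{square}), if $B$ is a piece of some $\pi\in\Pi$, then multiplication by $1_B$ is a projection of $W$ onto $W_B$ of norm at most $17$. Taking $B=[0,m)$, we see that $(W_n)$ is a Schauder decomposition of $W$. Let $P_n$ be the projection onto $W_n$.

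We identify $v\in V$ with $1_{\{n\}}\otimes v\in W_n$. Then $W_n$ is a $\gamma_n$-space, whose norm depends only on $n$ and $\gamma_n$. We denote this space by $Y(n,\gamma_n)$.

\begin{lemma}\label{orth}
The sequence $(\gamma_n)$ can be chosen so that, whenever $n\neq m$, all operators $T\colon W_n\to W_m$ and $S\colon W_m\to W_n$ satisfy $\beta(T)=0$ and $\beta(ST)=0$.
\end{lemma}

\begin{proof}
Fix $n\neq m$. Let $\mathcal A$ be the set of pairs $(\gamma,\gamma')$ for which there are operators $T\colon Y(n,\gamma)\to Y(m,\gamma')$ and $S\colon Y(m,\gamma')\to Y(n,\gamma)$ with $\beta(ST)\neq0$.

This set is analytic. Indeed, the norm of a fixed $v\in V$ in these spaces depends continuously on $\gamma$ and $\gamma'$. Code an operator by giving, for each $s$, a Cauchy sequence of rational vectors of $V$ that converges to the image of $z_s$. Being the code of a bounded operator is then a Borel condition, and $\beta(ST)$ is a Borel function of the two codes.

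By Lemma \ref{countable}, every section $\{\gamma:(\gamma,\gamma')\in\mathcal A\}$ is countable, so $\mathcal A$ is meagre by the Kuratowski--Ulam theorem. Hence a generic sequence $(\gamma_n)\in\mathcal P(\N)^\N$ satisfies the requirement on $\beta(ST)$ for all $n\neq m$. For a generic sequence the sets $\gamma_m\setminus\gamma_n$ are also infinite, and then $\beta(T)=0$ by Lemma \ref{trace}.
\end{proof}

We fix such a sequence. The traces now turn arbitrary operators into multipliers of the kind considered in Proposition \ref{key}.

\begin{lemma}\label{multiplier}
Let $A\subset\N$, let $T\colon W_A\to W$ be an operator, and put $f(n)=\beta(P_nT|_{W_n})$ for $n\in A$. Then $h(f\xi)\leq\|T\|\,h(\xi)$ for all admissible $h$ and all $\xi\in c_{00}(A)$.
\end{lemma}

\begin{proof}
Choose a linear functional $\xi^*$ on $c_{00}$ with $|\xi^*|\leq h$ and $\xi^*(f\xi)=h(f\xi)$. It has only finitely many non zero coordinates $\xi_m^*$. Let $k$ be such that $h_k=h$, let $F$ be a $D(k,4)$-face of $2^k$, and put
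$$
w=\xi\otimes\sum_{s\in F}\eps_sz_s,\qquad w^*=\xi^*\otimes\sum_{s\in F}\eps_sz_s^*.
$$
The norm of $W$ dominates $[h,k,4]$, so $\|w^*\|\leq|F|^{1-1/r_0}$ by (F1). Also $[h,k,4](w)=h(\xi)|F|^{1/r_0}$, and Lemma \ref{test} bounds the sum of the remaining terms $\rho_\tau(w)$. Thus
$$
\|w\|\leq\big(h(\xi)+\eta_k\|\xi\|_{\ell_1}\big)|F|^{1/r_0}.
$$
Averaging $w^*(Tw)$ over the signs and summing over the faces, we get
$$
\Big|\sum_{m,n}\xi_m^*\xi_n\,\beta_k(P_mT|_{W_n})\Big|\leq\|T\|\big(h(\xi)+\eta_k\|\xi\|_{\ell_1}\big).
$$
Let $k\to\infty$ through the indices with $h_k=h$. By Lemma \ref{orth} the terms with $m\neq n$ tend to $0$. So the left side tends to $\xi^*(f\xi)=h(f\xi)$.
\end{proof}

\subsection{The absorbing space $R$.}

Let $\mathcal R$ be the vector space of finitely supported families $u=(u_B)$, where $B$ runs over the non empty finite subsets of $\N$ and $u_B\in c_{00}(B)\otimes V$. We define two sequences of $q$-seminorms on $\mathcal R$. If $\rho_\tau=[h,k,i]$, put
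$$
\rho'_\tau(u)=\Big\|\Big(\Big(\sum_{\max B\leq\tau}h\big(g_s^{k,i}(u_B)\big)^2\Big)^{1/2}\Big)_{s\in2^k}\Big\|_{D(k,i)},
$$
and put $\rho'_\tau=0$ if $\rho_\tau=0$.

The second sequence takes care of the pairs $(B,\tau)$ with $\tau<\max B$. In the subsymmetric case, enumerate these pairs by ordering them first by $\max B$, then by $B$ in any fixed way, and then by $\tau$. If $(B,\tau)$ is the $b$th pair, put $\rho_b''(u)=\rho_\tau(u_B)$. In the Tsirelson case, put instead
$$
\rho''_b(u)=\max_{\max B=b}\Big\|\sum_{\tau<b}\rho_\tau(u_B)e_\tau\Big\|_E.
$$

Let $\tilde\rho_\tau$ be the $\ell_q$-sum of $\rho'_\tau$ and $\rho''_\tau$, and let $R_0$ be the completion of $\mathcal R$ under the norm $\|\sum_\tau\tilde\rho_\tau(u)e_\tau\|_E$. Finally, let $R$ be the completion of the space of finitely supported sequences $(u^j)_{j\in\N}$ in $\mathcal R$ under the norm
$$
\Big\|\sum_\tau\hat\rho_\tau\big((u^j)\big)\,e_\tau\Big\|_E,\qquad\text{where}\quad\hat\rho_\tau\big((u^j)\big)=\big\|\big(\tilde\rho_{\tau-j}(u^j)\big)_{j\leq\tau}\big\|_{\ell_q}.
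$$

\begin{lemma}\label{absorb}
\begin{itemize}
\item[(a)] $R$ has an unconditional Schauder decomposition, each term of which is isomorphic to $W_B$ for some finite set $B$.
\item[(b)] If $B_0<B_1<\ldots$ is a finite or infinite sequence of finite pieces of the same $\pi\in\Pi$, and $A=\bigcup_lB_l$, then $W_A\oplus R\cong R$.
\end{itemize}
\end{lemma}

\begin{proof}
For a family $\mathcal B$ of finite sets, let $R_0[\mathcal B]$ and $R[\mathcal B]$ be the closed spans of the components indexed by the sets $B\in\mathcal B$. Suppose that $\mathcal B=\{B_l\}$ is as in (b), or that it consists of a single arbitrary finite set, and let $A=\bigcup\mathcal B$. We claim that the map $w\mapsto u=(1_Bw)_{B\in\mathcal B}$ extends to an isomorphism of $W_A$ onto $R_0[\mathcal B]$.

Fix $w\in c_{00}(A)\otimes V$ and $\tau\in\N$. The seminorm $\rho_\tau$ does not see the sets $B$ with $\min B>\tau$. There is at most one $B\in\mathcal B$ with $\min B\leq\tau<\max B$. Put $c_\tau=\rho_\tau(1_Bw)$ for this $B$, and $c_\tau=0$ if there is none. Applying (\ref{square}) to each vector $g_s^{k,i}(w)$, we find
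$$
\tfrac1{34}\big(\rho'_\tau(u)+c_\tau\big)\leq\rho_\tau(w)\leq17\big(\rho'_\tau(u)+c_\tau\big).
$$
When $\mathcal B$ is a singleton this holds trivially. It remains to compare $\|\sum c_\tau e_\tau\|$ with $\|\sum\rho''_b(u)e_b\|$.

In the subsymmetric case, the non zero terms of $(\rho''_b(u))$ are the non zero terms of $(c_\tau)$ in the same order, so the two norms are equal. In the Tsirelson case, $\rho''_b(u)$ vanishes unless $b=\max B$ for some $B\in\mathcal B$, and then it equals $\|\sum_{\min B\leq\tau<b}c_\tau e_\tau\|$. So the two norms are equivalent by (T2). This proves the claim.

Changing the signs of the components $u^j_B$ is an isometry of $R$, so these components form an unconditional decomposition. As $(e_\tau)$ is equivalent to $(e_{\tau+j})$, the term with index $(B,j)$ is isomorphic to $R_0[\{B\}]$, and hence to $W_B$. This is (a).

Since $(e_\tau)$ is equivalent to $(e_{\tau+1})$, the map $(u^j)\mapsto\big(u^0,(u^{j+1})\big)$ is an isomorphism of $R[\mathcal B]$ onto $R_0[\mathcal B]\oplus R[\mathcal B]$. Thus $R[\mathcal B]\cong W_A\oplus R[\mathcal B]$. As $R[\mathcal B]$ is complemented in $R$, (b) follows.
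\end{proof}

\begin{lemma}\label{embed}
The space $W\oplus R$ embeds into $X$, provided in the Tsirelson case that $(m_\tau)$ grows fast enough.
\end{lemma}

\begin{proof}
Let $G_\tau$ be the finite dimensional space associated with the $\ell_q$-sum of $\rho_\tau$ and $\hat\rho_\tau$. By construction, $W\oplus R$ embeds into $(\sum G_\tau)_E$. Each $G_\tau$ is isometric to a finite dimensional subspace of $L_q$, so it $2$-embeds into $\ell_q^n$ for all large $n$. This settles the subsymmetric case.

In the Tsirelson case, the rank of $\rho''_b$ is at most $2^b$ times the sum of the ranks of the $\rho_\tau$, $\tau<b$. The formulas for the other seminorms then show that $\dim G_\tau$ is bounded by a number $d_\tau$ that depends neither on $(m_\tau)$ nor on $(\gamma_n)$. So we can choose $m_\tau$ in advance so large that all spaces of dimension at most $d_\tau$ $2$-embed into $\ell_\infty^{m_\tau}$. By (T1), $G_\tau$ then $4$-embeds into $[t_i^*]_{m_\tau<i\leq2m_\tau}$. By (T2), $(\sum G_\tau)_E$ embeds into $\Ts^*$.
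\end{proof}

\subsection{The reduction.}

\begin{proof}[Proof of Theorem \ref{general}]
Identify $W\oplus R$ with a subspace of $X$ and put
$$
X_x=W_{A_x}\oplus R.
$$
The space $X_x$ meets an open set if and only if $W_B\oplus R$ meets it for some finite $B\subset A_x$. This is an open condition on $x$, so the map $x\mapsto X_x$ is Borel.

Suppose first that $x\preceq y$, and take an infinite $M$ with $\pi=(x,y,M)\in\mathcal K$. Then $A_x\cap A_y$ is a piece of $\pi$, and $A_x\setminus A_y$ is a union of successive finite pieces of $\pi$. By Lemma \ref{absorb}(b),
$$
X_x\cong W_{A_x\cap A_y}\oplus W_{A_x\setminus A_y}\oplus R\cong W_{A_x\cap A_y}\oplus R.
$$
The last space is complemented in $X_y$, by means of multiplication by $1_{A_x}$. If also $y\preceq x$, then by symmetry it is isomorphic to $X_y$.

Now suppose that $x\not\preceq y$, and assume that there are operators $T\colon W_{A_x}\to X_y$ and $S\colon X_y\to W_{A_x}$ with $ST=\Id$. It suffices to derive a contradiction. Put $A=A_x\setminus A_y$. Let $Q$ be the natural projection of $X_y$ onto $W_{A_y}$, and let $Q_j$, $j\in\N$, be the projections onto the terms of the decomposition of $R$ in Lemma \ref{absorb}(a). For $n\in A$, set
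$$
c_j(n)=\beta(P_nSQ_jT|_{W_n}).
$$
The range of $Q_j$ is isomorphic to a finite sum of spaces $W_m$. So Lemma \ref{orth} gives:
\begin{equation}\label{columns}
\text{for each }j,\ \ c_j(n)=0\text{ for all but finitely many }n\in A.
\end{equation}
The series $Q=\sum_{m\in A_y}P_mQ$ converges pointwise, and no $n\in A$ belongs to $A_y$. Hence $\beta(P_nSQT|_{W_n})=0$, by Lemma \ref{orth} and the continuity of $\beta$ under pointwise limits. Since $ST=\Id$ and $\Id=Q+\sum_jQ_j$ pointwise, it follows that
\begin{equation}\label{rows}
\sum_jc_j(n)=1\qquad(n\in A).
\end{equation}
For $J\subset\N$ the projection $Q_J=\sum_{j\in J}Q_j$ is bounded, and
$$
f_J(n):=\beta(P_nSQ_JT|_{W_n})=\sum_{j\in J}c_j(n).
$$
In particular the series (\ref{rows}) converges absolutely, so $J\mapsto f_J(n)$ is continuous on $\mathcal P(\N)$. By Lemma \ref{multiplier}, every $f_J$ satisfies the hypothesis of Proposition \ref{key}.

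For $m\in\N$ and a clopen set $U$ with $x\in U$ and $y\notin U$, let $\mathcal O(U,m)$ be the set of those $J$ for which
$$
|f_J(n)-f_J(n')|>\tfrac12\quad\text{for some }n,n'\geq m\text{ with }U_n=U_{n'}=U.
$$
This set is open. To see that it is dense, let $J_0\subset[0,j_0)$ be given. By (\ref{columns}) there is an $n\geq m$ with $U_n=U$ and $c_j(n)=0$ for all $j<j_0$. By (\ref{rows}) there is a $j_1>j_0$ with $\sum_{j_0\leq j<j_1}c_j(n)>\frac12$. By (\ref{columns}) again, there is an $n'\geq m$ with $U_{n'}=U$ and $c_j(n')=0$ for all $j<j_1$. Then $J_0\cup[j_0,j_1)\in\mathcal O(U,m)$.

By Baire's theorem, some $J$ belongs to all the sets $\mathcal O(U,m)$. The function $f_J$ then contradicts Proposition \ref{key}.
\end{proof}

\begin{cor}
\begin{itemize}
\item[(a)] Every non reflexive space with an unconditional basis is analytic complete.
\item[(b)] For $2<p<\infty$, every subspace of $L_p[0,1]$ is either isomorphic to $\ell_2$ or analytic complete.
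\item[(c)] Each space $X$ of Theorem \ref{general} has a subspace whose isomorphism class is not a Borel subset of $\mathfrak B(X)$.
\item[(d)] For $1<p<\infty$, $p\neq2$, Lipschitz isomorphism between the subspaces of $\ell_p$ is a complete analytic equivalence relation.
\end{itemize}
\end{cor}

\begin{proof}
A separable space with an analytic complete subspace is analytic complete. The spaces in (a) contain $c_0$ or $\ell_1$ by James' theorem, and the non Hilbertian spaces in (b) contain $\ell_p$ by \cite{kp}. For (c), apply Theorem \ref{general} to an analytic equivalence relation with a non Borel class. For (d), recall that if two separable reflexive spaces are Lipschitz isomorphic, then each is isomorphic to a complemented subspace of the other \cite{hm}. So Lipschitz and linear isomorphism agree on the spaces $X_x$.
\end{proof}

\section{Tsirelson's space.}

The upper bound in Theorem \ref{tsirelson} rests on a general observation.

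\begin{lemma}\label{ultra}
For any separable Banach space $X$, the relation of having isomorphic ultrapowers, on $\mathfrak B(X)$, is Borel reducible to $\EK$.
\end{lemma}

\begin{proof}
We use continuous logic for Banach spaces \cite{bbhu,hi}. Fix a countable dense set of $[0,1]$-valued sentences, and let $\Th(Y)\in[0,1]^\N$ be the sequence of their values in a Banach space $Y$. Two theorems are needed. By \L o\'s' theorem, $\Th(\prod_{\mathcal U}Y_i)=\lim_{\mathcal U}\Th(Y_i)$. By the Keisler--Shelah theorem for Banach spaces, due to Henson and Stern, $\Th(Y)=\Th(Z)$ implies that $Y_{\mathcal U}$ and $Z_{\mathcal U}$ are isometric for some ultrafilter $\mathcal U$.

By \L o\'s' theorem, the set $\mathfrak T$ of all the sequences $\Th(Y)$ is compact. So is, for each integer $L\geq1$, the set $\mathsf F_L$ of pairs $(\Th(Y),\Th(Z))$ such that there is an isomorphism of $Y$ onto $Z$ of distortion at most $L$. Suppose that $Y$ is $L$-isomorphic to $Y'$, that $\Th(Y')=\Th(Z')$, and that $Z'$ is $L'$-isomorphic to $Z$. Then $Y_{\mathcal U}$ is $LL'$-isomorphic to $Z_{\mathcal U}$ for a suitable $\mathcal U$. Hence $\mathsf F=\bigcup_L\mathsf F_L$ is a $K_\sigma$ equivalence relation on $\mathfrak T$.

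If $Y$ and $Z$ have isomorphic ultrapowers, then $\Th(Y)\,\mathsf F\,\Th(Z)$. The converse follows from two applications of the Keisler--Shelah theorem, since an iterated ultrapower is an ultrapower. Finally, $\Th$ is Borel on $\mathfrak B(X)$. Indeed, a dense sequence in the unit ball of $Y$ can be selected in a Borel way, and the suprema and infima in a sentence may be taken over this sequence.
\end{proof}

For a finite dimensional space $G$, let $c(G)$ be the infimum of the distortions of its embeddings into $\ell_1$. We shall use the following fact twice:
\begin{itemize}
\item[($*$)] If $Y$ is infinite dimensional and $c$ is bounded on its finite dimensional subspaces, then $Y$ contains some $\ell_p$.
\end{itemize}
Indeed, a separable subspace of $Y$ embeds into an ultrapower of $\ell_1$, and hence into $L_1$. By Aldous' theorem \cite{al}, every subspace of $L_1$ contains some $\ell_p$.

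The decomposition of the ultrapower in the next proof follows the treatment of the convexified Tsirelson spaces by Johnson, Lindenstrauss and Schechtman \cite{jls}.

\begin{lemma}\label{rigid}
Subspaces of $\Ts$ with isomorphic ultrapowers are isomorphic.
\end{lemma}

\begin{proof}
Let $Y$ be a subspace of $\Ts$. As $Y$ is reflexive, the weak limit along $\mathcal U$ is a projection of $Y_{\mathcal U}$ onto $Y$. Let $N_Y$ be its kernel. For every $m$, the space $N_Y$ lies in the ultrapower of $[t_i]_{i\geq m}$. So (T3) gives $c(G)\leq C$ for all finite dimensional $G\subset N_Y$. By ($*$) and (T1), every operator from a subspace of $\Ts$ into $N_Y$ is strictly singular.

Let $Z$ be another subspace of $\Ts$, and let $\Phi\colon Y\oplus N_Y\to Z\oplus N_Z$ be an isomorphism with inverse $\Psi$. In matrix notation,
$$
\Psi_{11}\Phi_{11}=\Id_Y-\Psi_{12}\Phi_{21},\qquad\Phi_{11}\Psi_{11}=\Id_Z-\Phi_{12}\Psi_{21}.
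$$
As $\Phi_{21}$ and $\Psi_{21}$ are strictly singular, both products are Fredholm, and hence so is $\Phi_{11}\colon Y\to Z$. Thus $Y$ and $Z$ have isomorphic subspaces of finite codimension.

It remains to see that every subspace $Y$ of $\Ts$ is isomorphic to its hyperplanes. By (T2), every normalised block sequence spans a complemented subspace of $\Ts$: project each interval of coordinates onto the corresponding block by means of a norming functional. By the usual perturbation argument, $Y$ therefore has a complemented subspace with a basis equivalent to some $(t_{m_l})$ with $m_{l+1}\geq m_l+2$. This basis is equivalent to its shift, so $Y\cong Y\oplus\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsirelson}]
In view of Lemmas \ref{ultra} and \ref{rigid}, we only have to reduce $\EK$ to isomorphism on $\mathfrak B(\Ts)$.

We choose inductively finite intervals $I_0<I_1<\ldots$, spaces $G_n$ of finite dimension $d_n$, and operators $J_n$. At stage $n$, take $m$ beyond the intervals already chosen. If $n>0$, take it so large that (T3) holds for $d_{n-1}$. By ($*$) and (T1) there is an $m'$ such that $G_n=[t_i]_{m\leq i\leq m'}$ satisfies
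$$
c_n:=c(G_n)\geq2^nm.
$$
By (T1), for some $N\geq m'$ there is an operator $J_n\colon G_n\to[t_i]_{N<i\leq2N}$ with
$$
\|g\|/(4c_n)\leq\|J_ng\|\leq\|g\|\qquad(g\in G_n).
$$
Put $I_n=[m,2N]$.

For $0\leq k\leq n$, let $G_n(k)=\{g+2^kJ_ng: g\in G_n\}$. The norm of $g+2^kJ_ng$ lies between the maximum and the sum of $\|g\|$ and $2^k\|J_ng\|$. So $G_n(k)$ is $2^{k+1}$-isomorphic to $G_n$ and $(5\cdot2^{-k}c_n)$-isomorphic to $J_nG_n$. As $c(J_nG_n)\leq2$, this gives
\begin{equation}\label{distortion}
\tfrac12\,2^{-k}c_n\leq c(G_n(k))\leq10\cdot2^{-k}c_n.
\end{equation}
Moreover, the natural map from $G_n(k)$ to $G_n(k')$ has norm at most $2^{|k-k'|+1}$.

For $\alpha\in\prod_n\{0,\ldots,n\}$, let $Y_\alpha$ be the closed span of the spaces $G_n(\alpha(n))$. The map $\alpha\mapsto Y_\alpha$ is Borel. If $\alpha\,\EK\,\alpha'$, then by (T2) the natural maps combine to an isomorphism of $Y_\alpha$ onto $Y_{\alpha'}$.

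For the converse, let $\kappa_n(Y)$ be the supremum of $c(G)$ over all $G\subset Y$ of dimension at most $d_n$. Such a $G\subset Y_\alpha$ $3$-embeds into the $\ell_1$-sum of its projections onto the coordinates before $I_n$, in $I_n$ and after $I_n$. The first projection has dimension at most $\min I_n$, so its value of $c$ is at most $\min I_n\leq2^{-n}c_n$. The second lies in $G_n(\alpha(n))$. The third has $c\leq C$, by the choice of $I_{n+1}$. With (\ref{distortion}) we obtain
$$
\tfrac12\,2^{-\alpha(n)}c_n\leq\kappa_n(Y_\alpha)\leq30\,C\,2^{-\alpha(n)}c_n.
$$
If $Y_\alpha\cong Y_{\alpha'}$, then the ratios $\kappa_n(Y_\alpha)/\kappa_n(Y_{\alpha'})$ are bounded away from $0$ and $\infty$. Therefore $\alpha\,\EK\,\alpha'$.
\end{proof}

All the spaces in Theorem \ref{main} are minimal, whereas $\Ts$ has no minimal subspace. We do not know whether every minimal space that is not isomorphic to $\ell_2$ is analytic complete.

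\begin{thebibliography}{99}

\bibitem{al} D. Aldous: Subspaces of $L^1$, via random measures, \emph{Trans. Amer. Math. Soc.} 267 (1981).

\bibitem{bbhu} I. Ben Yaacov, A. Berenstein, C. W. Henson, A. Usvyatsov: Model theory for metric structures, in \emph{London Math. Soc. Lecture Note Ser.} 350 (2008).

\bibitem{cjt} P. Casazza, W. B. Johnson, L. Tzafriri: On Tsirelson's space, \emph{Israel J. Math.} 47 (1984).

\bibitem{cs} P. Casazza, T. Shura: \emph{Tsirelson's space}, Lecture Notes in Math. 1363, Springer (1989).

\bibitem{cu} W. Cuellar Carrera: Non-ergodic Banach spaces are near Hilbert, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{en} P. Enflo: A counterexample to the approximation problem in Banach spaces, \emph{Acta Math.} 130 (1973).

\bibitem{fg} V. Ferenczi, E. M. Galego: Some equivalence relations which are Borel reducible to isomorphism between separable Banach spaces, \emph{Israel J. Math.} 152 (2006).

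\bibitem{flr} V. Ferenczi, A. Louveau, C. Rosendal: The complexity of classifying separable Banach spaces up to isomorphism, \emph{J. London Math. Soc.} 79 (2009).

\bibitem{fr} V. Ferenczi, C. Rosendal: Ergodic Banach spaces, \emph{Adv. Math.} 195 (2005).

\bibitem{fr2} V. Ferenczi, C. Rosendal: Complexity and homogeneity in Banach spaces, in \emph{Banach spaces and their applications in analysis}, de Gruyter (2007).

\bibitem{g} W. T. Gowers: An infinite Ramsey theorem and some Banach-space dichotomies, \emph{Ann. of Math.} 156 (2002).

\bibitem{hm} S. Heinrich, P. Mankiewicz: Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces, \emph{Studia Math.} 73 (1982).

\bibitem{hi} C. W. Henson, J. Iovino: Ultraproducts in analysis, in \emph{London Math. Soc. Lecture Note Ser.} 262 (2002).

\bibitem{jls} W. B. Johnson, J. Lindenstrauss, G. Schechtman: Banach spaces determined by their uniform structures, \emph{Geom. Funct. Anal.} 6 (1996).

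\bibitem{js} W. B. Johnson, A. Szankowski: Complementably universal Banach spaces, \emph{Studia Math.} 58 (1976).

\bibitem{kp} M. I. Kadec, A. Pe\l czy\'nski: Bases, lacunary sequences and complemented subspaces in the spaces $L_p$, \emph{Studia Math.} 21 (1962).

\bibitem{ke} A. Kechris: \emph{Classical descriptive set theory}, Springer (1995).

\bibitem{kt} R. Komorowski, N. Tomczak-Jaegermann: Banach spaces without local unconditional structure, \emph{Israel J. Math.} 89 (1995); erratum, 105 (1998).

\bibitem{ku} O. Kurka: Tsirelson-like spaces and complexity of classes of Banach spaces, arXiv:1612.09334.

\bibitem{kl} D. Kutzarova, P.-K. Lin: Remarks about Schlumprecht space, \emph{Proc. Amer. Math. Soc.} 128 (2000).

\bibitem{lr} A. Louveau, C. Rosendal: Complete analytic equivalence relations, \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem{or} T. Oikhberg, C. Rosendal: Subspace structure of some operator and Banach spaces, arXiv:1009.3591.

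\bibitem{rk} N. de Rancourt, O. Kurka: The ergodicity of Orlicz sequence spaces, arXiv:2501.17756.

\bibitem{r1} C. Rosendal: Incomparable, non-isomorphic and minimal Banach spaces, \emph{Fund. Math.} 183 (2004).

\bibitem{r2} C. Rosendal: Cofinal families of Borel equivalence relations and quasiorders, \emph{J. Symbolic Logic} 70 (2005).

\bibitem{sz} A. Szankowski: Subspaces without the approximation property, \emph{Israel J. Math.} 30 (1978).

\end{thebibliography}
\end{document}
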